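\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rema}[equation]{Remark}
\newenvironment{definition}{\begin{defi}\rm}{\end{defi}}
\newenvironment{remark}{\begin{rema}\rm}{\end{rema}}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\bpo}[1]{\noindent{\sc Proof of #1: }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\diamond$\medskip}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\tofib}{\operatorname{tofib}}
\newcommand{\ev}{\operatorname{ev}}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\CD}{{\cal D}}
\newcommand{\CJ}{{\cal J}}
\newcommand{\CO}{{\cal O}}

\title{About multiple disjunction in dimension three\\ and the universality of configuration spaces}
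\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Goodwillie and Klein multiple disjunction estimate in the case that their theorem leaves out, that is for one-dimensional objects in a three-manifold.

We deduce that, for every $n$ and every compact oriented three-manifold $M$, the path components of the $n^{th}$ Goodwillie-Weiss approximation of the space of links of $M$ are exactly the Goussarov-Habiro $C_n$-equivalence classes of links. The same holds for tangles, framed links, surfaces with boundary and handlebodies.

Thus the configuration spaces that underlie the Kontsevich integral and the perturbative Chern-Simons theory carry an invariant that exists in all these three-manifolds, that involves no denominators, and whose strength is known exactly.
\end{abstract}

\begin{flushleft}
\begin{small}
A.M.S. subject classification: 57K16, 57R40, 18F50.
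\end{small}
\end{flushleft}

\section{Introduction}

The Kontsevich integral and the perturbative expansion of the Chern-Simons theory both extract invariants from a link by integrating over spaces of configurations of points. Lescop \cite{les} described the isomorphism that takes the first one to the second one in terms of the anomaly, and she used it to bound denominators. Integration loses all torsion information, and it requires restrictions on the ambient manifold. The {\em embedding calculus\/} of Goodwillie and Weiss \cite{w,gw} keeps instead the maps that an embedding of $P$ into $M$ induces between the configuration spaces of at most $n$ points, with all their compatibilities. It produces maps
$$\ev_n:\Emb(P,M)\longrightarrow T_n\Emb(P,M)$$
for any ambient manifold, and without any choice of coefficients.

In codimension at least three, these maps are controlled by the {\em multiple disjunction theorem\/} of Goodwillie and Klein \cite{gk}. Their connectivity estimate still makes sense for one-manifolds in a three-manifold, where it predicts that some maps are onto on path components, but this case is excluded from their theorem. Below, we first prove the missing estimate. We then use it to compute $\pi_0T_n\Emb(P,M)$ in geometric terms.

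\begin{definition}
\label{defgraph}
The letters $M$, $N$ and $V$ stand for compact connected oriented smooth three-manifolds. A {\em thick graph\/} is a compact manifold $P$ of dimension $1$, $2$ or $3$, equipped with a compact codimension zero submanifold $\partial_0P$ of $\partial P$, which may be empty, and with a decomposition into a collar of $\partial_0P$, $0$-handles and $1$-handles. The space $\Emb(P,M)$ consists of the smooth embeddings that are prescribed near $\partial_0P$, where they meet $\partial M$ transversally, and that map the rest of $P$ to the interior of $M$. Links, tangles, framed links, Seifert surfaces and knotted handlebodies are all of this form.

A {\em $C_n$-move\/} is the surgery along a tree clasper with $n+1$ disk-leaves, each of which cuts $P$ along one cross-section of a $1$-handle. For example, a $C_1$-move is a crossing change and a $C_2$-move is a Borromean move. Isotopies and $C_n$-moves generate the {\em $C_n$-equivalence\/} of Goussarov \cite{gu} and Habiro \cite{h1}.
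\end{definition}

The homotopy limits and the spaces $T_n\Emb(P,M)$ that occur in our two results are reviewed in Section~\ref{secdef}.

\begin{theorem}
\label{thdis}
Let $A_1,\dots,A_r$ be pairwise disjoint thick graphs in $M$, and set $A_S=\bigcup_{i\in S}A_i$. Then the map
$$\Emb(A_1\cup\dots\cup A_r,M)\longrightarrow\holim_{S\subsetneq\{1,\dots,r\}}\Emb(A_S,M)$$
is onto on path components.
\end{theorem}

In other words, any coherent family of proper sublinks comes from a link. For $r=3$, this amounts to saying that an isotopy of $A_1$ across $A_2\cup A_3$ can be deformed so that all the crossings with $A_2$ occur before those with $A_3$. The estimate is sharp, because Brunnian tangles show that the map need not be injective on path components.

\begin{theorem}
\label{thclass}
For any thick graph $P$ in $M$ and any integer $n\geq1$, the map $\ev_n$ induces a bijection
$$\frac{\pi_0\Emb(P,M)}{C_n\mbox{\rm -equivalence}}\longrightarrow\pi_0T_n\Emb(P,M).$$
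\end{theorem}

A $C_n$-move does not change the Vassiliev invariants of degree less than $n$, and for classical knots these invariants determine the $C_n$-equivalence class \cite{gu}, \cite[Section 6]{h1}. This gives the following corollary.

\begin{corollary}
Every Vassiliev invariant of degree less than $n$ of links or tangles of $M$, with values in any abelian group, factors in a unique way through $\pi_0T_n\Emb(P,M)$. Two long knots of the cube have the same image in this set if and only if no such invariant distinguishes them.
\end{corollary}

\begin{remark}
For links, Theorem~\ref{thclass} says more than a comparison with the Vassiliev invariants of degree less than $n$. The Borromean rings are not $C_3$-equivalent to the unlink, although the invariants of degree at most $3$ do not separate these two links \cite[Section 7]{h1}.
\end{remark}

The closest earlier results concern a single arc. For an arc in the cube, the statement of Theorem~\ref{thclass} was conjectured by Budney, Conant, Scannell and Sinha \cite{bcss}, who treated the case $n=3$. Budney, Conant, Koytcheff and Sinha \cite{bcks} proved that the map is well-defined in this setting. Kosanovi\'c \cite{k} proved that it is well-defined and onto for one arc in any $M$, by computing the layers of the tower. With the help of the work of Boavida de Brito and Horel \cite{bh}, she also obtained the injectivity for one arc in the cube over ${\bf Q}$, over ${\bf Z}_p$ when $n\leq p+2$, and over ${\bf Z}$ when $n\leq7$. Homological versions of the tower have been compared with the Vassiliev theory by Voli\'c \cite{v} and Moriya \cite{m}, and Jin \cite{j} showed that the tower detects the Milnor invariants of string links.

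Our proofs use neither the layers nor a spectral sequence. The new ingredient is the induction of Section~\ref{secdis}. When one obstacle is parallel to the boundary, the disjunction problem reduces to a problem with one obstacle less, for other arcs in another manifold. The general case reduces to this one by means of parallel copies of the obstacle. Three ideas are borrowed. We subdivide a cube of parameters as in the elementary proof of homotopy excision in \cite{dkp}. Lemma~\ref{lembrun} adapts an argument of Habiro \cite{h2} on Brunnian links, see also \cite{my}. Section~\ref{secclass} uses a variant of the Goodwillie punctured knot model \cite{gw,k}.

\section{First definitions on cubes and on spaces of embeddings}
\label{secdef}

An {\em equivalence\/} is a weak homotopy equivalence. A map is {\em $k$-connected\/} if all its homotopy fibers are $(k-1)$-connected. Thus a map is $0$-connected if it is onto on $\pi_0$, and a $1$-connected map is bijective on $\pi_0$.

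\begin{definition}
Let $T$ be a nonempty finite set. A {\em $T$-cube\/} $X$ is a family of spaces $X_S$, for $S\subseteq T$, with commuting maps $X_S\to X_{S'}$ for $S'\subseteq S$. A {\em complex\/} is a set $\CD$ of subsets of $T$ that contains all the subsets of its elements. We set
$$X_{\CD}=\holim_{S\in\CD}X_S.$$
The complex of the proper subsets of $S$ is denoted by $\partial S$. The cube $X$ is {\em $k$-cartesian\/} if $X_T\to X_{\partial T}$ is $k$-connected, and it is {\em cartesian\/} if this map is an equivalence. For $x\in X_T$, the {\em total fiber\/} $\tofib_xX$ is the homotopy fiber of this map over the image of $x$. Each of its points has an {\em underlying\/} point of $X_T$.

A map of $T$-cubes $X\to Y$ is {\em full at\/} $x\in X_T$ if it induces a surjection from $\pi_0\tofib_xX$ to $\pi_0\tofib_yY$, where $y$ is the image of $x$.
\end{definition}

When $\CD$ contains $\partial S$ but not $S$, there is a homotopy pullback square
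\begin{equation}
\label{eqpull}
\begin{array}{ccc}
X_{\CD\cup\{S\}}&\longrightarrow&X_S\\
\downarrow&&\downarrow\\
X_{\CD}&\longrightarrow&X_{\partial S}.
\end{array}
\end{equation}
A map of $T$-cubes will also be regarded as a cube with one more direction. The following rules are standard, see \cite[Section 1]{g}.

\begin{lemma}
\label{lemcube}
Let $f:X\to Y$ be a map of $T$-cubes.
\begin{enumerate}
\item $f$ is $k$-cartesian if and only if, for any $y\in Y_T$, the $T$-cube of the homotopy fibers of $f$ over the images of $y$ is $k$-cartesian.
\item If $f$ is $0$-cartesian, then it is full at every point. The converse holds when $X$ is $0$-cartesian.
\item If $Y$ is cartesian, then $f$ is $k$-cartesian if and only if $X$ is, and the total fibers of $X$ are those of the cubes of homotopy fibers of $f$.
\item If $f$ and $Y$ are $0$-cartesian, then so is $X$. A composition of $0$-cartesian maps of $T$-cubes is $0$-cartesian.
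\end{enumerate}
\end{lemma}
\bp
Let $Z$ be the homotopy pullback of $X_{\partial T}\to Y_{\partial T}\leftarrow Y_T$. Then $f$ is $k$-cartesian exactly when $X_T\to Z$ is $k$-connected. Comparing the homotopy fibers of $X_T$ and $Z$ over $Y_T$ gives (1). Comparing them over $X_{\partial T}$ gives (2), since every component of $X_{\partial T}$ is reached from $X_T$ when $X$ is $0$-cartesian. The map $Z\to X_{\partial T}$ is a base change of $Y_T\to Y_{\partial T}$, and this gives (3). Assertion (4) holds because $0$-connected maps are stable under base change and composition.
\eop

We use the usual consequences of the isotopy extension theorem \cite{c} without further comment, and we round corners when needed. Restriction to a compact submanifold is a fibration, whose fibers are spaces of embeddings of the remaining handles into the exterior of this submanifold. Spaces of collars are contractible. Up to equivalence, a space of embeddings is unchanged when the complement of a thick graph in the target is replaced by its exterior or by the complement of its core. It is also unchanged when the free boundary $\overline{\partial P\setminus\partial_0P}$ is removed from the source.

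A {\em strand\/} is a thick graph $[0,1]\times D^{p-1}$ with $\partial_0=\{0,1\}\times D^{p-1}$. It is an {\em arc\/} when $p=1$. A {\em system\/} is a finite, possibly empty, disjoint union of strands. A {\em half-ball\/} of $N$ is a collar of a disk of $\partial N$.

\begin{remark}
\label{rkbound}
When $r\geq2$, Theorem~\ref{thdis} only involves disjoint boundary conditions for the $A_i$, and we need not check that they can be realized. Indeed, if each $A_i$ embeds, then the $A_i$ embed disjointly by general position. Otherwise, both sides are empty.
\end{remark}

\begin{lemma}
\label{lembm}
Let $B_1,\dots,B_s$ be pairwise disjoint thick graphs in $M$, with $s\geq1$, and let $\Phi$ be a fiber bundle over $M$. The cube of the restrictions of $\Phi$ to the $M\setminus B_S$ is $1$-cartesian. It is $(s+1)$-cartesian if each $B_i$ is a $0$-handle.
\end{lemma}
\bp
Every square face of this cube is a homotopy pushout of open sets. Its edges are $1$-connected, and they are $2$-connected in the second case. According to the higher Blakers-Massey theorem \cite[Theorem 2.3]{g}, such a cube with $k$-connected edges is $(1+s(k-1))$-cartesian.
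\eop

\begin{definition}
Remove the free boundary of $P$. Let $\CO_n$ be the poset of the open subsets of $P$ that are disjoint unions of an open collar of $\partial_0P$ and of at most $n$ open disks. For an open subset $U$ of $P$ that contains $\partial_0P$, set
$$T_n\Emb(U,M)=\holim_{U'\in\CO_n,\;U'\subseteq U}\Emb(U',M).$$
The restrictions define $\ev_n:\Emb(U,M)\to T_n\Emb(U,M)$, which is an equivalence when $U\in\CO_n$.
\end{definition}

\begin{theorem}[Weiss {\cite[Sections 6 and 10]{w}}]
\label{thw}
Let $(J_i)_{i\in T}$ be pairwise disjoint closed subsets of $U$ that avoid $\partial_0P$. If $|T|\geq n+1$, then the $T$-cube
$$S\longmapsto T_n\Emb\Bigl(U\setminus\bigcup_{i\notin S}J_i,M\Bigr)$$
is cartesian.
\end{theorem}

\begin{lemma}
\label{lemdisks}
If $U$ is a disjoint union of an open collar and of finitely many open disks, then $\ev_n:\Emb(U,M)\to T_n\Emb(U,M)$ is $(n+1)$-connected.
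\end{lemma}
\bp
For a set $S$ of disks of $U$, let $U_S$ be their union with the collar. Then $\Emb(U_S,M)$ is equivalent to the space of configurations of points of $M$ indexed by $S$, with a frame of $\dim P$ vectors at each point. The fibers of the map that forgets one point are frame bundles over complements of the other points. By Lemmas~\ref{lemcube}(1) and \ref{lembm}, the cube indexed by the subsets of $S$ is therefore $|S|$-cartesian when $|S|\geq2$. Add the subsets with more than $n$ elements one at a time. Square~(\ref{eqpull}) shows that
$$\Emb(U,M)\longrightarrow\holim_{|S|\leq n}\Emb(U_S,M)$$
is $(n+1)$-connected. The corresponding map for $T_n\Emb$ is an equivalence by Theorem~\ref{thw}, and $\ev_n$ is an equivalence between the two targets.
\eop

\section{Classical properties of claspers and of Brunnian tangles}
\label{secclas}

An {\em $n$-tree\/} is a clasper as in Definition~\ref{defgraph}, that is a simple strict tree clasper of degree $n$ in the language of \cite{h1}. The result of the surgery on an embedding $u$ along a union $G$ of disjoint trees is denoted by $u^G$. We need the following facts from \cite[Propositions 3.4 and 3.7, Theorems 3.17 and 4.3]{h1}.

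\begin{theorem}[Habiro]
\label{thh}
Let $n\geq1$.
\begin{enumerate}
\item $C_{n+1}$-equivalence implies $C_n$-equivalence.
\item Any embedding that is $C_n$-equivalent to $u$ is isotopic to $u^G$ for some union $G$ of disjoint $n$-trees.
\item When an edge of an $n$-tree of $G$ passes across a strand of $u$, the $C_{n+1}$-equivalence class of $u^G$ does not change.
\item A regular neighborhood of an $n$-tree is a ball that meets $u$ along a trivial tangle with $n+1$ strands. The surgery takes place in this ball, where it preserves the isotopy class of every proper subtangle.
\end{enumerate}
\end{theorem}

These facts are stated for arcs and circles in \cite{h1}. They are proved by ambient isotopies and by identities between surgeries in handlebodies that avoid the strands. Hence the thickness of the strands plays no role.

\begin{lemma}
\label{lembrun}
Let $n\geq1$. Let $u=u_0\cup\dots\cup u_n$ be a system of $n+1$ strands of $V$ that lie in pairwise disjoint half-balls $B_0,\dots,B_n$. Let $k=k_0\cup\dots\cup k_n$ be a system with the same ends, each proper subsystem of which is isotopic to the corresponding subsystem of $u$. Then $k$ is $C_n$-equivalent to $u$.
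\end{lemma}
\bp
When $n=1$, move $k_0$ to $u_0$ by an ambient isotopy, and then move $k_1$ to $u_1$ across $u_0$. This only requires crossing changes.

Let $n\geq2$. After an ambient isotopy, $k_n=u_n$. Let $k'$ and $u'$ be obtained by deleting this strand. We first check that they satisfy the hypotheses in the exterior of $u_n$. Fix $i<n$. There is a diffeomorphism $\phi$ of $V$, equal to the identity near $\partial V$, such that $\phi\circ u_j=k_j$ for all $j\neq i$. It preserves $V\setminus u_n$. Inside their half-balls, isotope the $u_j$, for $j\notin\{i,n\}$, into the region where $\phi$ is the identity. This isotopy and its image under $\phi$ have the same end, and they both avoid $u_n$. Hence $k'\setminus k_i$ is isotopic to $u'\setminus u_i$ in $V\setminus u_n$, as required.

By induction and by Theorem~\ref{thh}(2), $k$ is isotopic to $u^G$, where $G$ is a union of disjoint $(n-1)$-trees whose leaves are on $u'$. Shrink the leaves and the nodes of $G$. Then push $G$ out of $B_n$ by an isotopy supported near $B_n$. In general position, only edges cross $u_n$ during this isotopy. Let $G'$ be the result. By Theorem~\ref{thh}(3), $k$ is $C_n$-equivalent to
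$$u^{G'}=(u')^{G'}\cup u_n.$$
Now $(u')^{G'}$ lies in $V\setminus B_n$, and it is isotopic in $V$ to $(u')^G$, hence to $k'$, hence to $u'$. Since $B_n$ is a half-ball, the isotopy can be chosen in $V\setminus B_n$. Thus $u^{G'}$ is isotopic to $u$.
\eop

\begin{lemma}
\label{lemball}
The path component of a trivial tangle $A$ in $\Emb(A,D^3)$ is weakly contractible.
\end{lemma}
\bp
Assume that the strands are three-dimensional. The group of the diffeomorphisms of $D^3$ that fix the boundary fibers over this component. The fiber is the analogous group for the exterior of $A$, which is a handlebody. Both groups are weakly contractible by theorems of Hatcher \cite{ha1,ha2}. Restriction to two-dimensional strands is an equivalence. The homotopy fibers of the restriction to arcs have contractible components, which differ by numbers of twists. These components lie in distinct isotopy classes, because the self-linking numbers of the strands separate them. So the component of $A$ is the same for arcs, up to equivalence.
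\eop

\section{Families of arcs parametrized by a cube}
\label{secfam}

Let $P$ be a system of arcs of $N$, and let $E=\Emb(P,N)$. An {\em obstacle\/} is a system of arcs of $N$ that avoids the ends of $P$. The heart of Theorem~\ref{thdis} is the following statement, for $m\geq1$.

\medskip
\noindent$(D_m)$ {\em For any $N$, any $P$ and any pairwise disjoint obstacles $Q_1,\dots,Q_m$, the cube $S\mapsto\Emb(P,N\setminus Q_S)$ is $0$-cartesian.}

\begin{remark}
\label{rkthick}
Since $N$ is arbitrary, $(D_m)$ also applies in the complement of an additional obstacle. Moreover, it remains true when $P$ is any thick graph without $0$-handles. Indeed, the collar may be discarded. The homotopy fiber of the restriction from a system to its cores is a space of normal framings, which does not depend on $S$. So this restriction is a cartesian map of cubes, and Lemma~\ref{lemcube}(4) applies.
\end{remark}

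In this section, we translate $(D_m)$ into an extension property.

\begin{definition}
A {\em constraint\/} on a finite cubical complex $K$ is a finite family of pairs $(Q_j,K_j)$, where the $Q_j$ are pairwise disjoint obstacles and the $K_j$ are subcomplexes. A map from a subcomplex of $K$ to $E$ is {\em admissible\/} if it sends the points of $K_j$ to embeddings that avoid $Q_j$, for every $j$. An {\em admissible homotopy\/} is a homotopy through admissible maps.

Let $I=[0,1]$. The {\em outer faces\/} of $I^m$ and its {\em inner corner\/} are
$$F_S=\{t\in I^m;\ t_i=1\mbox{ for all }i\in S\},\qquad L=\{t\in I^m;\ t_i=0\mbox{ for some }i\}.$$
In particular, $I^m=F_\emptyset$ is an outer face. A constraint on $I^m$ is {\em outer\/} if all the $K_j$ are outer faces. It is {\em solvable\/} if every admissible map on $L$ extends to an admissible map on $I^m$.

The {\em principal part\/} of an outer constraint consists of the pairs whose face has codimension $0$ or $1$. Let $R_0$ be the union of the obstacles paired with $I^m$, and let $R_i$ be the union of those paired with $F_{\{i\}}$. The {\em principal cube\/} of the constraint is $S\mapsto\Emb(P,N\setminus(R_0\cup R_S))$.
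\end{definition}

\begin{lemma}
\label{lemhep}
If $f:K\to E$ is admissible, then any admissible homotopy of its restriction to a subcomplex extends to an admissible homotopy of $f$.
\end{lemma}
\bp
Extend over the remaining cells $\sigma$ by increasing dimension, by means of a retraction of $\sigma\times I$ onto $\sigma\times\{0\}\cup\partial\sigma\times I$. When $\sigma\subseteq K_j$, all the values that are used avoid $Q_j$.
\eop

\begin{lemma}
\label{lempush}
Let $(Q_j,K_j)_j$ be an outer constraint on $I^d$, with $d\geq0$, and let $C$ be an obstacle disjoint from the $Q_j$. Assume that the constraint on $I^{d+1}$ made of the $(Q_j,K_j\times I)$ and of $(C,I^d\times\{1\})$ is solvable. Then any admissible map $f:I^d\to E$ that avoids $C$ on $L$ is admissibly homotopic, relative to $L$, to a map that avoids $C$ everywhere.
\end{lemma}
\bp
The inner corner of $I^{d+1}$ is $I^d\times\{0\}\cup L\times I$. Extend the map made of $f$ and of the constant homotopy on $L$.
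\eop

\begin{lemma}
\label{lemfaces}
Assume $(D_k)$ for $1\leq k<m$. If the principal cube of an outer constraint on $I^m$ is $0$-cartesian, then this constraint is solvable.
\end{lemma}
\bp
Let $T=\{1,\dots,m\}$, and let $X$ be the principal cube. Send each subset of $T$ to its characteristic vector. This identifies the nerve of the poset of all the subsets with $I^m$, the nerve of $\partial T$ with $L$, and the nerve of the poset of the supersets of $S$ with $F_S$. Since the maps of $X$ are inclusions, $X_{\partial T}$ is the space of the maps on $L$ that are admissible for the principal part, and $X_T$ is sent to constant maps. By hypothesis, any point of $X_{\partial T}$ is thus admissibly homotopic to a map that extends. It extends as well by Lemma~\ref{lemhep}. So the principal part is solvable.

We conclude by induction on $m$. There is nothing left to do when $m=1$. In general, the induction hypothesis and the $(D_k)$ show that all the outer constraints on $I^k$ are solvable for $1\leq k<m$. Start with an admissible map on $L$, and extend it to a map $f$ that satisfies the principal part. We impose the other pairs $(C,F)$ one at a time.

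Such a face $F$ is a cube of dimension $d\leq m-2$, whose inner corner is $F\cap L$. The pairs that are already imposed restrict to an outer constraint on $F$. Since $d+1<m$, Lemma~\ref{lempush} deforms $f_{|F}$, relative to $F\cap L$, to a map that avoids $C$, without violating these pairs. Extend this homotopy by the constant one on $L$, and then to $I^m$ by Lemma~\ref{lemhep}.
\eop

\section{Proof of the disjunction theorem}
\label{secdis}

We say that an obstacle $C$ is {\em peripheral\/} with respect to other obstacles if there are pairwise disjoint embedded disks, one for each arc of $C$, such that each disk is bounded by this arc and by an arc of $\partial N$, has its interior in the interior of $N$, and avoids the other obstacles and the ends of $P$. These disks may meet $P$. We use the following special case of $(D_{m+1})$ as an intermediate step.

\medskip
\noindent$(D'_{m+1})$ {\em The cube of $(D_{m+1})$ is $0$-cartesian whenever $Q_{m+1}$ is peripheral with respect to $Q_1,\dots,Q_m$.}

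\begin{lemma}
\label{lemind1}
For any $m\geq1$, $(D_m)$ implies $(D'_{m+1})$.
\end{lemma}

\begin{lemma}
\label{lemind2}
For any $m\geq1$, $(D_1),\dots,(D_m)$ and $(D'_{m+1})$ together imply $(D_{m+1})$.
\end{lemma}

Statement $(D_1)$ is general position for arcs in a three-manifold. The two lemmas therefore give $(D_m)$ for all $m$. Before proving them, we deduce the theorem.

\medskip
\bpo{Theorem~\ref{thdis}}
The case $r=1$ is trivial, so let $r\geq2$. First assume that all the $A_i$ are systems. Forgetting $A_r$ is a map of $\{1,\dots,r-1\}$-cubes. Its cubes of fibers are $0$-cartesian by $(D_{r-1})$ and Remark~\ref{rkthick}, and Lemma~\ref{lemcube}(1) concludes.

In general, forgetting $A_i$ amounts to forgetting its $1$-handles, and then its $0$-handles one at a time. Apply Lemma~\ref{lemcube}(4) in each direction in turn. We are left with cubes in which each direction forgets either some $1$-handles or one $0$-handle. All the spaces of such a cube fiber over the space of the embeddings of the part that is never forgotten. By Lemma~\ref{lemcube}(1) and (3), we may fix this part and replace $M$ by its exterior. If no direction forgets a $0$-handle, then we are in the case of systems. If one does, then the cubes of fibers in this direction are cubes of frame bundles over complements, and they are $1$-cartesian by Lemma~\ref{lembm}.
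\eop

\bpo{Lemma~\ref{lemind1}}
Set $C=Q_{m+1}$ and $T=\{1,\dots,m\}$. We must prove that the inclusion of $T$-cubes
$$X_S=\Emb(P,N\setminus(Q_S\cup C))\longrightarrow Y_S=\Emb(P,N\setminus Q_S)$$
is $0$-cartesian. The cube $X$ is $0$-cartesian by $(D_m)$. By Lemma~\ref{lemcube}(2), it suffices to prove that this inclusion is full at any $x\in X_T$. This property only depends on the path component of $x$. So we may identify $P$ with its image under $x$, and assume that it is transverse to the disks that make $C$ peripheral.

Extend these disks slightly beyond $C$, and call their union $\Delta$. Thicken $\Delta$ to a union of half-balls $B=\Delta\times[-1,1]$, which contains $C$. Thicken $P$ to a system $W$ of three-dimensional strands. We choose $B$ and $W$ so thin that they avoid the $Q_i$, for $i\leq m$, and that
$$W\cap B=(d_1\cup\dots\cup d_k)\times[-1,1],$$
where the $d_j$ are small disjoint disks around the points of $P\cap\Delta$. Set $H=W\cup B$, and consider the restrictions
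$$G_S=\Emb(H,N\setminus Q_S)\longrightarrow\Emb(W,N\setminus Q_S)\longrightarrow Y_S.$$

The second map of cubes is cartesian, as in Remark~\ref{rkthick}. Let us examine the first one. Its fibers over $w\in\Emb(W,N\setminus Q_T)$ are the spaces of the embeddings of
$$\overline{H\setminus W}=\overline{\Delta\setminus(d_1\cup\dots\cup d_k)}\times[-1,1]$$
into the exterior of $w(W)$ that avoid $Q_S$, and that are prescribed along $B\cap\partial N$ and along the annuli $\partial d_j\times[-1,1]$. The surface $\overline{\Delta\setminus(d_1\cup\dots\cup d_k)}$ is obtained from a collar of $(\Delta\cap\partial N)\cup\partial d_1\cup\dots\cup\partial d_k$ by attaching $k$ bands, which join the circles $\partial d_j$ to $\Delta\cap\partial N$. Thus $\overline{H\setminus W}$ is a thick graph without $0$-handles. By $(D_m)$ in the exterior of $w(W)$, and by Remark~\ref{rkthick}, the cube of these fibers is $0$-cartesian. Lemma~\ref{lemcube}(1) and (4) now show that $G\to Y$ is $0$-cartesian.

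Let $G'_S\subseteq G_S$ consist of the embeddings that are the identity on $B$. It is a fiber of the fibration $G_S\to\Emb(B,N\setminus Q_S)$, whose base is a space of collars. Hence $G'_S\to G_S$ is an equivalence, and $G'\to Y$ is $0$-cartesian. In particular, $G'\to Y$ is full at the inclusion of $H$.

Any $e\in G'_S$ is injective and fixes $B$, so that $e(P)\cap B=P\cap B$. Since $C$ lies in $B$ and avoids $P$, it avoids $e(P)$. Therefore $G'\to Y$ factors through $X$, and the inclusion of $H$ is sent to $x$. It follows that $X\to Y$ is full at $x$.
\eop

\bpo{Lemma~\ref{lemind2}}
Set $C=Q_{m+1}$. We are going to prove the following assertion.

\medskip
\noindent$(*)$ {\em Let $f:I^m\to E$ be admissible for the constraint $(Q_i,F_{\{i\}})_{i\leq m}$, and assume that $f$ avoids $C$ on $L$. Then $f$ is admissibly homotopic, relative to $L$, to a map that avoids $C$ everywhere.}
\medskip

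Let us first see why this is enough. As in the proof of Lemma~\ref{lemfaces}, $(D_{m+1})$ follows if the constraint $(Q_i,F_{\{i\}})_{i\leq m+1}$ on $I^{m+1}$ is solvable, since an admissible map on $I^{m+1}$ contracts admissibly to its value at $(1,\dots,1)$. Take an admissible map on $I^m\times\{0\}\cup L\times I$. By Lemma~\ref{lemhep}, it extends to a map on $I^m\times I$ that satisfies the conditions about $Q_1,\dots,Q_m$. Apply $(*)$ to the face $I^m\times\{1\}$, and extend the resulting homotopy relative to the inner corner by Lemma~\ref{lemhep} again. This solves the constraint.

To prove $(*)$, choose a tubular neighborhood $C\times D^2$ of $C=C\times\{0\}$ that avoids $Q_1,\dots,Q_m$ and the ends of $P$. For $e\in E$, the projection of $e(P)\cap(C\times D^2)$ to $D^2$ is compact, and it has measure zero because $P$ is one-dimensional. So $e$, and all the nearby embeddings, avoid $C\times\delta$ for some small closed disk $\delta\subset D^2$. By compactness, there is a regular grid that cuts $I^m$ into small cubes $b$ such that $f$ avoids some $C\times\delta_b$ on the whole of $b$. Choose nonzero points $z_b\in\delta_b$ on pairwise distinct rays from the origin, and set
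$$C_b=C\times\{z_b\}.$$
The bands $C\times[0,z_b]$ avoid $Q_1,\dots,Q_m$ and all the other copies $C_{b'}$. Hence, {\em in the exterior of $C_b$, the obstacle $C$ is peripheral with respect to $Q_1,\dots,Q_m$ and to the other copies.}

Order the small cubes lexicographically. Let $K_b$ be the union of $L$ and of the cubes that precede $b$. Then $K_b\cap b$ is exactly the inner corner of $b$. Indeed, each lower facet of $b$ lies in $L$ or in an earlier cube, and an earlier cube is lower than $b$ in at least one coordinate. We shall only use homotopies that are admissible for the following constraint on the grid:
\begin{equation}
\label{eqgrid}
(Q_i,F_{\{i\}})\ \mbox{ for }i\leq m,\qquad(C_{b'},b')\ \mbox{ for all the small cubes }b'.
\end{equation}

Assume that $f$ already avoids $C$ on $K_b$. For any small cube $b'$, the intersection $b\cap b'$ either is an outer face of $b$ or is contained in the inner corner of $b$. Consider the outer constraint on $b$ made of the pairs $(C_{b'},b\cap b')$ of the first kind and of the pairs $(Q_i,b\cap F_{\{i\}})$ such that $b$ meets $F_{\{i\}}$. It contains the pair $(C_b,b)$. Form the corresponding constraint on $b\times I$ as in Lemma~\ref{lempush}, with $C$ on the face $b\times\{1\}$. Its principal cube is a cube of embeddings into the complement of $C_b$, and its last obstacle is $C$. So it is $0$-cartesian by $(D'_{m+1})$, and the constraint is solvable by Lemma~\ref{lemfaces}.

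Lemma~\ref{lempush} now deforms $f_{|b}$, relative to the inner corner of $b$, to a map that avoids $C$. Together with the constant homotopy on $K_b$, this is a homotopy on $K_b\cup b$ that is admissible for (\ref{eqgrid}). Extend it to $I^m$ by Lemma~\ref{lemhep}. The new map avoids $C$ on $K_b\cup b$. Assertion $(*)$ is obtained after the last small cube.
\eop

\section{From total fibers to $C_n$-moves}

Theorem~\ref{thdis} allows us to drill out arcs without losing any component of a total fiber. After a suitable drilling, the strands lie in disjoint half-balls, and Lemma~\ref{lembrun} applies.

\begin{proposition}
\label{proptot}
Let $(A_i)_{i\in T}$ be pairwise disjoint strands of $N$, with $|T|\geq2$. Let $u$ be their inclusion, and let $X_S=\Emb(A_S,N)$. Then the embedding that underlies any point of $\tofib_uX$ is $C_{|T|-1}$-equivalent to $u$.
\end{proposition}
\bp
Choose disjoint tubular neighborhoods of the $A_i$, and draw an arc parallel to $A_i$ on the side of each of them. Let $C$ be the union of these arcs, and let $V$ be its exterior. What remains of each tubular neighborhood in $V$ is a ball that meets $\partial V$ along a disk. So the $A_i$ lie in disjoint half-balls of $V$.

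Set $X'_S=\Emb(A_S,V)$. Let $Z$ be the $(T\cup\{c\})$-cube of Theorem~\ref{thdis} for the $A_i$ and $A_c=C$. It maps to the cube whose value at $S$ is $\Emb(C,N)$ if $c\in S$, and a point otherwise. The latter cube is cartesian, because it is constant in the directions of $T$. The cube of the fibers over the inclusion of $C$ is $X'\to X$. By Theorem~\ref{thdis} and Lemma~\ref{lemcube}(3) and (1), $X'\to X$ is $0$-cartesian. Hence it is full at $u$.

The embedding that underlies a point of $\tofib_uX$ is therefore isotopic in $N$ to an embedding $k$ that underlies a point of $\tofib_uX'$. All the proper subsystems of $k$ are isotopic in $V$ to those of $u$. By Lemma~\ref{lembrun}, $k$ is $C_{|T|-1}$-equivalent to $u$ in $V$, and hence in $N$.
\eop

\section{Proof of the classification theorem}
\label{secclass}

A {\em segment\/} of $P$ is a subset $[a,b]\times D^{p-1}$ of one of its $1$-handles $[0,1]\times D^{p-1}$, with $0<a<b<1$. Fix a finite set $\CJ$ of disjoint segments, with $n+1$ segments in each $1$-handle. For $S\subseteq\CJ$, set
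$$P_S=P\setminus\bigcup_{J\in\CJ\setminus S}J,\qquad X_S=\Emb(P_S,M),\qquad Y_S=T_n\Emb(P_S,M).$$
Let $\CD_n$ be the complex of the subsets of $\CJ$ with at most $n$ elements. We have a commutative square
$$\begin{array}{ccc}
\Emb(P,M)=X_{\CJ}&\longrightarrow&X_{\CD_n}\\
\downarrow&&\downarrow\\
T_n\Emb(P,M)=Y_{\CJ}&\longrightarrow&Y_{\CD_n}.
\end{array}$$
Its bottom map is an equivalence by Theorem~\ref{thw} and Square~(\ref{eqpull}). Theorem~\ref{thclass} is therefore a direct consequence of the next three lemmas.

\begin{lemma}
\label{lemA}
The map $X_{\CD_n}\to Y_{\CD_n}$ is bijective on $\pi_0$.
\end{lemma}

\begin{lemma}
\label{lemB}
Two $C_n$-equivalent embeddings have the same image in $\pi_0T_n\Emb(P,M)$.
\end{lemma}

\begin{lemma}
\label{lemC}
The map $\pi_0X_{\CJ}\to\pi_0X_{\CD_n}$ is onto, and two embeddings with the same image are $C_n$-equivalent.
\end{lemma}

\bpo{Lemma~\ref{lemA}}
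When $|S|\leq n$, every $1$-handle is cut at least once in $P_S$. So $P_S$ is a disjoint union of a collar and of disks, and $X_S\to Y_S$ is $(n+1)$-connected by Lemma~\ref{lemdisks}. Each homotopy fiber of $X_{\CD_n}\to Y_{\CD_n}$ is thus a homotopy limit of $n$-connected spaces over $\CD_n$. The nerve of $\CD_n$ has dimension at most $n$. By obstruction theory, these fibers are nonempty and connected.
\eop

\bpo{Lemma~\ref{lemB}}
Let $u$ and $k$ differ by one $C_n$-move. This move takes place in a ball $D$ that meets $u(P)$ along $n+1$ segments $(J_i)_{i\in T}$, which need not belong to $\CJ$. By Theorem~\ref{thh}(4), the restrictions of $u$ and $k$ lie in the component of a trivial tangle in $\Emb(J_S,D)$, for every $S\subsetneq T$. These components are weakly contractible by Lemma~\ref{lemball}, and so is their homotopy limit. Hence $u$ and $k$ have the same image in $\pi_0\holim_{S\subsetneq T}\Emb(J_S,D)$. Extend the embeddings by $u$ outside $D$, and apply $\ev_n$. We find that $u$ and $k$ have the same image in
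$$\pi_0\holim_{S\subsetneq T}T_n\Emb\Bigl(P\setminus\bigcup_{i\notin S}J_i,M\Bigr),$$
and this set is $\pi_0T_n\Emb(P,M)$ by Theorem~\ref{thw}.
\eop

\bpo{Lemma~\ref{lemC}}
Let $T\subseteq\CJ$ have at least $n+1$ elements, and let $T^c=\CJ\setminus T$. Let $X^-$ and $X^+$ be the $T$-cubes defined by
$$X^-_S=X_S,\qquad X^+_S=X_{S\cup T^c}.$$
They have the following properties.
\begin{enumerate}
\item[(a)] The cube $X^-$ is $0$-cartesian.
\item[(b)] The restriction $X^+\to X^-$ is $0$-cartesian, and hence full at every point.
\item[(c)] For $u\in X_{\CJ}$, the embedding that underlies any point of $\tofib_uX^+$ is $C_n$-equivalent to $u$.
\end{enumerate}
Indeed, all these spaces map to $X_\emptyset$, and their homotopy fibers are spaces of embeddings of segments into the exterior of an embedded $P_\emptyset$. By Lemma~\ref{lemcube}(1) and (3), (a) and (b) follow from Theorem~\ref{thdis} in this exterior. For (a), the thick graphs are the segments of $T$. For (b), we add the union of the segments of $T^c$ as one more thick graph. Similarly, by taking fibers over $X_{T^c}$, we identify $\tofib_uX^+$ with the total fiber of Proposition~\ref{proptot} for the segments of $T$ in the exterior of $u(P_{T^c})$. Since $|T|-1\geq n$, this proposition and Theorem~\ref{thh}(1) give (c).

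Now go from $\CD_n$ to the complex of all the subsets of $\CJ$ by adding one subset at a time, in order of increasing cardinality. Let $\CD\subset\CD'=\CD\cup\{T\}$ be one of the steps. By (a) and Square~(\ref{eqpull}), $X_{\CD'}\to X_{\CD}$ is onto on $\pi_0$. This proves the first assertion.

For the second one, it is enough to prove the following statement for each step, and to apply it repeatedly. {\em If two embeddings $u$ and $k$ have the same image in $\pi_0X_{\CD}$, then $u$ is $C_n$-equivalent to an embedding that has the same image as $k$ in $\pi_0X_{\CD'}$.}

Let $\CD^T$ be the complex of the subsets of $\CJ$ that do not contain $T$. It contains $\CD$. Any $S\in\CD^T$ has a smallest superset in $\CD^T$ that contains $T^c$, namely $S\cup T^c$. By cofinality, $X_{\CD^T}$ is thus equivalent to $X^+_{\partial T}$. Consider the diagram
$$\begin{array}{ccccc}
X_{\CJ}&\longrightarrow&X_{\CD'}&\longrightarrow&X_T\\
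\downarrow&&\downarrow&&\downarrow\\
X_{\CD^T}&\longrightarrow&X_{\CD}&\longrightarrow&X_{\partial T}
\end{array}$$
and its vertical homotopy fibers over the images of $u$:
$$\tofib_uX^+\longrightarrow F\longrightarrow\tofib_uX^-.$$
The second map is an equivalence by Square~(\ref{eqpull}), and the composition is onto on $\pi_0$ by (b). So the first map is onto on $\pi_0$.

The image of $k$ in $X_{\CD'}$, together with a path from the image of $k$ to the image of $u$ in $X_{\CD}$, is a point of $F$. Lift its component to $\tofib_uX^+$. The underlying embedding has the same image as $k$ in $\pi_0X_{\CD'}$, and it is $C_n$-equivalent to $u$ by (c).
\eop

\begin{remark}
Theorem~\ref{thclass} does not present the set of $C_n$-equivalence classes by diagrams, and it does not say whether two links that are $C_n$-equivalent for all $n$ are isotopic. It turns both problems into equivalent problems about maps between configuration spaces.
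\end{remark}

\end{document}
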